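# The orthogonal group and $(\infty,n)$-categories with adjoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, we construct an action of the topological group $O(n)$ on the $\infty$-category of $(\infty,n)$-categories with adjoints. Coordinate reflections act by reversing morphisms, and a full turn acts by taking double adjoints. The construction does not use the cobordism hypothesis.

## Overview

An $(\infty,n)$-category has $2^n$ opposites. By a theorem of Barwick–Schommer-Pries [BSP], these account for all symmetries of the theory, whose automorphism group is $O(1)^n$. More symmetry is expected when morphisms have adjoints, since string diagrams can then be rotated. Lurie predicted that $O(n)$ acts on the $\infty$-category $\mathrm{AdjCat}_n$ of $(\infty,n)$-categories with adjoints [Lur, §4.4]. This action is also the starting point for the dagger $n$-categories with adjoints of [F+], where the full automorphism group is conjectured to be $PL(n)$.

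In this article we construct the action.

**Main Theorem.** *For every $n\ge1$, the action of $O(1)^n$ on $\mathrm{AdjCat}_n$ by opposites extends to an action of the topological group $O(n)$. For $n\geq 2$, a full turn of the first coordinate plane sends each $1$-morphism to its double adjoint.*

For $n=1$ there is nothing to prove. For $n=2$, Ferrer–Müller–Penneys–Stehouwer [FMPS] construct the action on the $(3,1)$-category of ordinary $2$-categories with adjoints. For general $n$, the action has been expected to follow from the cobordism hypothesis with singularities, or from the factorization homology conjectured by Ayala–Francis [AF]. We know of no earlier unconditional construction. We do not compute the full automorphism group.

One step of our argument resembles the proof by Ozornova–Rovelli–Verity [ORV] that the Gray tensor product is compatible with saturation. There the Gray product is a cartesian product with a marking. Their problem therefore involves no new cells: one shows, in stages, that the two-out-of-six property forces the missing markings.

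We reduce the construction of a coherent group action to a problem of the same kind. String diagrams are defined as maps out of marked grids in $\mathbb R^n$, and they form a sheaf. Direction by direction, two-out-of-six forces every equivalence between such sheaves to respect the markings. This makes $\mathrm{AdjCat}_n$ a subcategory of a category on which changes of coordinates already act. Invariance of a subcategory is a property, which we check on generators by an argument in the plane.

Sheaves of labelled stratifications appear in [MW, AFR], and our meshes are a loose form of those in [DD, Hei]. The planar argument is a coherent version of bending strings with companions and conjoints [GP, Mye]. Along the way we obtain a cubical model for $\mathrm{AdjCat}_n$, in the spirit of [ABS].

## 1. Background on multiple categories and their diagrams

Throughout, *category* means $\infty$-category, and sheaves take values in spaces unless stated otherwise. Polyhedra are finite-dimensional, locally compact and second countable. A functor is *bicartesian* if it is both a cartesian and a cocartesian fibration.

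### 1.1. Multiple categories and companions

**Definition 1.1.** An *$n$-uple category* is an $n$-simplicial space $X$ that is a complete Segal space in each variable. These form a category $\mathrm{Mult}_n$.

For a presheaf $K$ in the directions other than $e$, we write $X^e(K)$ for the category $[m]\mapsto\mathrm{Map}(K\boxtimes\Delta[m]_e,X)$. Here $\boxtimes$ is the external product, and the subscript gives the direction. The double category $X^{s,e}(K)$ is defined likewise, with $s$ horizontal and $e$ vertical.

A *cube* is a point of $X_{1,\dots,1}$. It is *$e$-invertible* if it is invertible as an arrow in direction $e$. By completeness, this is the same as being degenerate in direction $e$. The $e$-invertible cubes form a union of components and are closed under composition in every direction.

An *$(\infty,n)$-category* is an $n$-uple category for which every $X_{m_1,\dots,m_{i-1},0,\bullet,\dots,\bullet}$ is constant. It *has adjoints* if all $i$-morphisms with $0<i<n$ have left and right adjoints. Every $n$-uple category $X$ has a largest subobject $GX$ that is an $(\infty,n)$-category.

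**Remark 1.2.** Let $X$ be a Segal object in $\mathrm{Mult}_{n-1}$ with $X_0$ constant. Then $X$ is complete in direction $1$ as soon as $X_{\bullet,0,\dots,0}$ is. Indeed, by interchange, an element that is invertible in direction $1$ is invertible, hence degenerate, in all other directions. So our $(\infty,n)$-categories are the usual complete $n$-fold Segal spaces; compare [JFS, §2].

For a double category $Y$, let $Y_0$ be its category of objects and vertical arrows, and $Y_1$ its category of horizontal arrows and squares.

**Definition 1.3.** A *companion datum* for a vertical arrow $f\colon x\to y$ is a factorization
$$1_x\xrightarrow{\ \eta\ }h\xrightarrow{\ \varepsilon\ }1_y$$
of $1_f$ in $Y_1$, lying over $(1,f)$ followed by $(f,1)$ in $Y_0^2$, such that the horizontal composite $c\colon h\to h$ of $\eta$ and $\varepsilon$ is invertible. A *conjoint datum* is defined in the same way with $(1,f)$ and $(f,1)$ exchanged. We call $Y$ an *equipment* if every vertical arrow has both.

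The following facts are standard [Shu, Rui].

**Lemma 1.4.**

1. *In a companion or conjoint datum, $\eta$ is cocartesian for $Y_1\to Y_0^2$. The space of data for a given $f$ is empty or contractible.*
2. *$Y$ is an equipment if and only if $Y_1\to Y_0^2$ is bicartesian. Cocartesian lifts are obtained by horizontal composition with the squares $\eta$, and cartesian lifts with the squares $\varepsilon$. Maps of equipments preserve both.*
3. *Equipments form a reflective subcategory of bisimplicial spaces, closed under filtered colimits.*

*Proof.* Pasting $\varepsilon$ onto the side of a square is inverse to precomposing with $\eta$. One composite is the identity because $\varepsilon\eta=1_f$, and the other is precomposition with $c$. This applies equally after whiskering, and produces the cocartesian lifts.

Conversely, a cocartesian $\eta$ determines the factorization uniquely, and $c\eta\simeq\eta$ gives $c\simeq1$. Reversing the vertical direction gives the cartesian statements. By (1), being an equipment is locality with respect to maps between finite bisimplicial spaces, which proves (3). ∎

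Let $H$ be an $(\infty,2)$-category and $V$ a wide subcategory of its underlying category. Let $\mathrm{Sq}(H,V)_{m,k}$ be the space of functors from the Gray product $[m]\otimes[k]$ to $H$ that send each $\{i\}\times[k]$ into $V$. We omit $V$ when it contains all arrows.

We use the following result. It was stated by Gaitsgory–Rozenblyum [GR, Ch. 10] and follows from Loubaton's effectivity theorem [Lou]; see [LR].

**Theorem 1.5.** *The functor $\mathrm{Sq}$ is an equivalence from pairs $(H,V)$ to double categories in which every vertical arrow has a companion. The inverse sends $Y$ to $(GY,Y_0)$, with $Y_0$ embedded by taking companions.*

A square of $\mathrm{Sq}(H,V)$ with horizontal sides $u,v$ and vertical sides $a,a'$ is a $2$-morphism $a'u\Rightarrow va$, and squares compose by pasting. This has three consequences.

* The map from squares to their boundaries is naturally a pullback of the corresponding map for $H$.
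* A conjoint of a vertical arrow is a right adjoint. In particular, $\mathrm{Sq}(H)$ and its transpose are both equipments exactly when $H$ has adjoints.
* The squares of $\mathrm{Sq}(H)$ with trivial horizontal sides form the opposites of the hom-categories of $H$.

**Definition 1.6.** For a set $A$ of directions, let $\square^A$ be the external product of the $\Delta[1]_s$ for $s\in A$. For $e\notin A$, consider the condition
$$(F_{A,e})\qquad X^e(\square^A)\to X^e(\partial\square^A)\ \text{ is bicartesian.}$$
An $n$-uple category is *fibrant* if it satisfies all these conditions. The full subcategory $\mathrm{Fib}_n$ of fibrant objects is stable under permuting and reversing directions.

**Remark 1.7.** Suppose that $(F_{A,e})$ holds whenever $s\in A\subseteq\{s\}\cup J$. Then $X^{s,e}(K)$ is an equipment for every $K$ in the directions $J$. If $K$ is a cube, the functor in Lemma 1.4(2) is a composite of pullbacks of the functors in $(F_{A,e})$. The general case follows by taking limits.

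### 1.2. Marked grids and sheaves of diagrams

**Lemma 1.8.**

1. *A functor $D\to C$ is a localization if, for every $[m]\to C$, the category of lifts to $D$ is weakly contractible.*
2. *Let $\mathcal C$ be a reflective subcategory of multisimplicial spaces, closed under filtered colimits. Consider a map of multisimplicial sheaves on a polyhedron whose stalks become equivalences after reflection into $\mathcal C$. It induces an equivalence on maps into every $\mathcal C$-valued sheaf.*

*Proof.* Part (1) is Hinich's criterion [Hin]; see also [MG]. For (2), reflection into $\mathcal C$-valued sheaves commutes with stalks, because the corresponding right adjoints commute. Stalks detect equivalences of sheaves on a polyhedron. ∎

**Definition 1.9.** A *wall* over a polyhedron $B$ is a closed subpolyhedron $\Sigma\subset B\times\mathbb R$ with discrete fibres.

For an open set $O\subseteq B\times\mathbb R$ and a chain $t=(t_0\le\dots\le t_m)$, put
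$$B_t=\{b\in B:\ [t_0,t_m]\subset O_b,\ \ t_i\notin\Sigma_b\text{ for all }i\}.$$
These open sets form a simplicial sheaf $P(O,\Sigma)_m=\coprod_tB_t$ on $B$. An edge is *thin* at $b$ if $[t_0,t_1]$ misses $\Sigma_b$.

For a sheaf of categories $Y$ on $B$, let $\Xi^\Sigma Y(O)$ be the space of maps $P(O,\Sigma)\to Y$ that invert the thin edges.

A *gap* over $b$ is a component of $O_b\setminus\Sigma_b$. Gaps form a sheaf of posets $\mathrm{Gap}(O,\Sigma)$ on $B$. Two gaps are comparable when they lie in the same component of $O_b$.

**Lemma 1.10.** *We have $\Xi^\Sigma Y(O)\simeq\mathrm{Map}(\mathrm{Gap}(O,\Sigma),Y)$, and this is a sheaf in $O$. For $\Sigma\subseteq\Sigma'$, the map $\Xi^\Sigma Y\to\Xi^{\Sigma'}Y$ is a monomorphism. Its image consists of the maps that invert the edges missing $\Sigma$.*

*Proof.* By Lemma 1.8(2) we may take $B$ to be a point. A surjection of linear orders is a localization by Lemma 1.8(1), and this gives the first and last claims.

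The category of gaps is obtained from the homotopy type of $O\setminus\Sigma$ by freely attaching an arrow for each point of $O\cap\Sigma$. Each term of this pushout is a cosheaf in $O$, which gives the sheaf condition. ∎

**Definition 1.11.** A *mesh* over a polyhedron $S$ is a sequence $\Sigma=(\Sigma^1,\dots,\Sigma^n)$, where $\Sigma^k$ is a wall over $S\times\mathbb R^{k-1}$. Regard $X\in\mathrm{Mult}_n$ as a constant sheaf on $S$, and put
$$\mathcal D^\Sigma X=\Xi^{\Sigma^n}\cdots\Xi^{\Sigma^1}X,$$
with $\Xi^{\Sigma^k}$ applied in direction $k$. This is a sheaf on $S\times\mathbb R^n$. Its sections are the *diagrams subordinate to $\Sigma$*. The sheaf $\mathcal DX$ of all diagrams is the filtered colimit of these sheaves over all meshes.

Explicitly, a *grid* $t$ of size $(m_1,\dots,m_n)$ consists of chains $t^k_0\le\dots\le t^k_{m_k}$. It is *regular* at $s\in S$ if every set
$$\prod_{j<k}[t^j_0,t^j_{m_j}]\times\{t^k_i\}$$
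misses $\Sigma^k_s$. A grid with $m_k=1$ is a *thin $k$-edge* if the projection of its box to $\mathbb R^k$ misses $\Sigma^k_s$.

Let $S_t\subseteq S$ be the open set where $t$ is regular and its box lies in $O$. A diagram on $O$ subordinate to $\Sigma$ is then a map of $n$-simplicial spaces
$$Q(S,O,\Sigma):=\coprod_t|S_t|\longrightarrow X$$
that sends thin $k$-edges to arrows invertible in direction $k$. We call its values *labels*.

A diagram $D$ has a cube $c_p(D)$ at each point $p=(b,y)$, defined recursively. The arrow from the gap just below $y$ to the gap just above $y$ is labelled by a germ $D_p$ of a diagram in $X_{\bullet,\dots,\bullet,1}$, and we set $c_p(D)=c_b(D_p)$. Thus $c_p(D)$ is the label of a box around $p$ whose sides are chosen from the last to the first, each small in terms of those already chosen. It depends only on the restriction of $D$ to the fibre through $p$.

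**Lemma 1.12.** *The map $\mathcal D^\Sigma X\to\mathcal DX$ is a monomorphism. A diagram $D$ lies in its image if and only if, for every $k$, the cube $c_p(D)$ is $k$-invertible whenever the projection of $p$ is not in $\Sigma^k$.*

*Proof.* Let $\Sigma\subseteq\Sigma'$. By Lemma 1.10 and induction on $n$, the sheaf $\mathcal D^\Sigma X$ is the subsheaf of $\mathcal D^{\Sigma'}X$ on which the $\Sigma$-thin edges are inverted. This gives the first claim and the necessity of the condition.

Sufficiency is local, so let $D$ be subordinate to $\Sigma'$. Near any point of the base, the label of an edge in direction $n$ is a finite composite of germs $D_p$. Its cubes are therefore composites of cubes of $D$.

By induction on $n$, it follows that a diagram whose cubes lie in an $n$-uple subcategory takes values in that subcategory. Applied to $X_{\bullet,\dots,\bullet,0}\subseteq X_{\bullet,\dots,\bullet,1}$, this shows that $D$ inverts the $\Sigma$-thin $n$-edges. The same observation, with the lemma for $n-1$, handles the other directions. ∎

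**Remark 1.13.** Sheaves of gaps commute with base change and are invariant under fibrewise increasing homeomorphisms. Moreover, $\Xi^\varnothing Y$ is the pullback to $B\times\mathbb R$ of the sheaf of objects of $Y$. We obtain the following operations.

1. Call a PL open embedding $h$ over $S$ *triangular* if its $k$-th coordinate depends only on $(s,x_1,\dots,x_k)$ and increases with $x_k$. Then $h^*\mathcal DX\simeq\mathcal DX$, naturally in $X$.
2. If $D$ is subordinate to a mesh with $\Sigma^k=\varnothing$, we may substitute any PL function $f(s,x_k)$ for $x_k$, monotone or not. The resulting diagram $f^*D$ has the same first $k$ walls, and its later walls are pulled back.
3. Reflecting $x_k$ reverses the $k$-th direction of a grid. So $\mathcal D$ is $O(1)^n$-equivariant.

**Definition 1.14.** Let $T$ be a polyhedron and $W\subseteq T\times\mathbb R^n$ an open set. Consider the pairs $(S,O)$, where $S\to T$ is a PL map and $O\subseteq S\times_TW$ is open. A morphism $(S',O')\to(S,O)$ is a PL map $f$ over $T$ with $(f\times\mathrm{id})(O')\subseteq O$.

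An object of $\mathcal B(W)$ is a presheaf on these pairs that is a sheaf for each fixed $S$, together with a collection of *bounded* subsheaves of its restriction to the slice over each $(S,O)$. Morphisms are the maps of presheaves that carry bounded subsheaves into bounded subsheaves.

We regard $\mathcal DX$ as an object of $\mathcal B(W)$. A subsheaf over $(S,O)$ is bounded if, locally on $O$, it is contained in $\mathcal D^\Sigma X$ for some mesh $\Sigma$ over $S$.

Base changes and fibrewise open embeddings induce isomorphisms on slices. So $\mathcal B(W)$ is contravariantly functorial for both, and the equivalences in Remark 1.13(1) and (3) are equivalences in $\mathcal B(W)$.

## 2. The main theorem

The precise statement is the following.

**Theorem 2.1.** *For every $n\ge1$, the topological group $O(n)$ acts on $\mathrm{AdjCat}_n$ with the following properties.*

1. *The restriction to $O(1)^n$ is the action by opposites.*
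2. *For $n\ge2$, the loop of rotations of the $(x_1,x_2)$-plane, suitably oriented, induces an automorphism of each $C\in\mathrm{AdjCat}_n$ that sends every $1$-morphism $f$ to $f^{RR}$.*

Composing with classifying maps gives the following.

**Corollary 2.2.** *A real vector bundle of rank $n$ determines a local system of categories on its base with fibre $\mathrm{AdjCat}_n$. For a sum of line bundles, this is the local system given by opposites.*

### 2.1. The formal part of the proof

We deduce Theorem 2.1 from three propositions, which are proved in the remaining subsections.

**Proposition 2.3.** *The functor $G$ restricts to an equivalence $\mathrm{Fib}_n\simeq\mathrm{AdjCat}_n$.*

**Proposition 2.4.** *If $T$ is contractible, then $\mathcal D\colon\mathrm{Mult}_n\to\mathcal B(T\times\mathbb R^n)$ is a monomorphism of categories. That is, it induces monomorphisms on mapping spaces, and every equivalence $\mathcal DX\simeq\mathcal DY$ comes from an equivalence $X\simeq Y$.*

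**Proposition 2.5.** *Let $\sigma$ exchange two adjacent coordinates, and let $\sigma X$ be obtained by exchanging the corresponding directions of $X$. There is an equivalence $\sigma^*\mathcal DX\simeq\mathcal D(\sigma X)$ in $\mathcal B(T\times\mathbb R^n)$, natural in $X\in\mathrm{Fib}_n$.*

A continuous family of linear maps is rarely piecewise linear, so we first replace $GL_n(\mathbb R)$ by a group of PL approximations.

Let $E(T)$ be the group of germs, along $T\times\{0\}$, of PL open embeddings of $T\times\mathbb R^n$ over $T$ that fix $T\times\{0\}$. For $h\in E(T)$, let $\partial h(t)$ be the finite set of matrices that occur as fibrewise derivatives of $h$ arbitrarily near $(t,0)$. Put
$$E_k=\operatorname*{colim}_{\tau_0\to\infty}E(\Delta^k\times[\tau_0,\infty)).$$

Let $\Gamma_k$ be the set of pairs $(g,h)$, with $g\colon\Delta^k\to GL_n(\mathbb R)$ continuous and $h\in E_k$, such that the matrices in $\partial h(s,\tau)$ converge to $g(s)$ as $\tau\to\infty$, uniformly in $s$. By the chain rule, $\Gamma$ is a simplicial group. It contains the constant linear maps.

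**Lemma 2.6.** *The homomorphism $\Gamma\to\mathrm{Sing}\,GL_n(\mathbb R)$ is a trivial Kan fibration.*

*Proof.* We are given $g$ on $\Delta^k$, and $h$ over $\partial\Delta^k\times[\tau_0,\infty)$. We extend each coordinate function $f$ of $h$ over $T=\Delta^k\times[\tau_0,\infty)$.

Near a point of $\partial\Delta^k\times[\tau_0,\infty)$, extend $f$ by a local PL retraction. Near any other point $(s,\tau)$, use the corresponding row of the constant matrix $g(s)$. This gives a locally finite open cover $(U_i)$ of $T$ and local extensions $f_i$. If the $U_i$ are small enough, the errors in their fibrewise derivatives tend to zero at infinity.

Choose PL functions $\rho_i\ge0$ on $T$ such that $\rho_i\geq1$ outside a compact subset of $U_i$, and such that some $\rho_i$ vanishes at each point. Near the zero section, the function $\max_i(f_i-\rho_i)$ is PL and extends $f$. It vanishes on the zero section, and its fibrewise derivatives are among those of the $f_i$.

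For large $\tau$, the resulting map is fibrewise Lipschitz-close to an invertible linear map. It is therefore a germ of an open embedding. ∎

**Lemma 2.7.** *For $(g,h)\in\Gamma_k$, the element $h\in E_k$ is a finite product of triangular germs, coordinate reflections and adjacent transpositions.*

*Proof.* Contracting $\Delta^k$, write $g=g_0g_1\cdots g_N$ with $g_0$ constant and $\|g_i-1\|<1/4$ for $i\ge1$. Here we use the operator norm associated with the supremum norm. Take $h_0=g_0$, lift $g_1,\dots,g_{N-1}$ by Lemma 2.6, and define the last lift by $h=h_0\cdots h_N$.

Gaussian elimination factors $h_0$. So we may assume that all derivatives of $h$ are within $1/2$ of the identity. The same then holds for
$$H_j=(h^1,\dots,h^j,x_{j+1},\dots,x_n),$$
so each $H_j$ is an orientation-preserving element of $E_k$. The germ $H_jH_{j-1}^{-1}$ changes only the $j$-th coordinate. It becomes triangular when that coordinate is moved to the last place, and $h$ is the product of these germs. ∎

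*Proof of Theorem 2.1.* Let $\mathcal K_k$ be the filtered colimit of the categories $\mathcal B(W)$, where $W$ ranges over the neighbourhoods of $\Delta^k\times[\tau_0,\infty)\times\{0\}$ for all $\tau_0$. The group $E_k$ acts on $\mathcal K_k$, compatibly with the simplicial operators.

The neighbourhoods $\{\|x\|<r(\tau)\}$, with $r$ positive and PL, are cofinal. Each is triangularly homeomorphic to $T\times\mathbb R^n$ with $T$ contractible. By Proposition 2.4, the functor $\mathcal D\colon\mathrm{Fib}_n\to\mathcal K_k$ is thus a filtered colimit of monomorphisms. It is therefore an equivalence onto a replete subcategory $\mathcal A_k\subseteq\mathcal K_k$.

Let $(g,h)\in\Gamma_k$. Lemma 2.7, Remark 1.13 and Proposition 2.5 give an equivalence $h^*\circ\mathcal D\simeq\mathcal D\circ w$ for some automorphism $w$ of $\mathrm{Fib}_n$. Hence $h$ preserves $\mathcal A_k$. Preserving a subcategory is a property, so the choice of factorization plays no further role.

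The $\mathcal A_k$ now form a functor on the Grothendieck construction of $[k]\mapsto B\Gamma_k$. This functor inverts every morphism, so it factors through the classifying space, which is $B\Gamma$. By Lemma 2.6, we have $B\Gamma\simeq BO(n)$. We transport the action to $\mathrm{AdjCat}_n$ by Proposition 2.3. Both $\mathcal D$ and $G$ are $O(1)^n$-equivariant, which proves (1).

For (2), write a quarter turn as the product of the three shears
$$x_1\mapsto x_1-x_2,\qquad x_2\mapsto x_2+x_1,\qquad x_1\mapsto x_1-x_2.$$
The loop of rotations is homotopic to the resulting concatenation of twelve paths of shears. By the proof of Lemma 2.6, each path lifts to an edge of $\Gamma$ that is triangular for one of the two orderings of $x_1,x_2$. Transport along such an edge is the equivalence of Remark 1.13(1). The automorphism of $\mathcal DX$ induced by the loop is therefore a composite of these equivalences and those of Proposition 2.5.

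Apply it to the hyperplane $x_1=0$ labelled by $f$. Shears move the hyperplane and keep its label. By Remark 2.13 below, an exchange keeps the label of a coordinate hyperplane. It replaces the label of a slanted hyperplane by its companion or its conjoint, according to the sign of the slope. Each half turn thus takes one companion and one conjoint, which amounts to taking an adjoint. Both half turns take it on the same side. ∎

### 2.2. Proof of Proposition 2.3

We make a fibrant $n$-uple category globular one direction at a time. Two lemmas will show that this can be undone.

**Lemma 2.8.** *Let $Y\to Y'$ be a map of equipments that induces bicartesian functors between the fibres of $Y_1\to Y_0^2$ and $Y'_1\to (Y'_0)^2$. Then*
$$q\colon Y_1\to Y'_1\times_{(Y'_0)^2}Y_0^2$$
*is bicartesian.*

*Proof.* By Lemma 1.4, the source and target of $q$ are bicartesian over $Y_0^2$, and $q$ preserves both kinds of lifts. So each arrow $u$ of $Y_0^2$ gives an adjunction $u_!\dashv u^*$ between fibres that is compatible with $q$. By adjunction, $u_!$ preserves the arrows that are cocartesian for the restriction of $q$ to a fibre.

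It follows that a cocartesian lift over $Y_0^2$, followed by a cocartesian lift in a fibre, is $q$-cocartesian. The cartesian case is dual. ∎

The next lemma is a form of the adjointability criterion for lax squares in [JFS, §7].

Let $C$ be a category enriched in double categories, with $j$ the vertical and $k$ the horizontal direction of its homs. Consider the following $(\infty,2)$-category $A$.

* Its objects are the arrows $a\colon x\to y$ of $C$.
* Its morphisms $a\to a'$ are the triples $(u,v,\alpha)$, with $\alpha\colon va\to a'u$ a $k$-arrow.
* Its $2$-morphisms consist of $j$-arrows $\varphi\colon u\to u'$ and $\psi\colon v\to v'$, together with a square $\alpha\to\alpha'$ over $(\psi a,a'\varphi)$.

Up to reversing direction $k$, it is obtained by applying $\mathrm{Sq}$ levelwise in direction $j$.

**Lemma 2.9.** *Suppose that the homs of $C$ and their transposes are equipments. Then an arrow of $C$ has an adjoint with respect to $j$-arrows if and only if it has one with respect to $k$-arrows. If all arrows have both adjoints, then $A$ has adjoints.*

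*Proof.* Taking companions identifies the categories of $j$-arrows and of $k$-arrows in each hom, compatibly with composition in $C$. This proves the first claim.

Every morphism of $A$ is a composite of morphisms $(1,v,1)$, $(1,1,\alpha)$ and $(u,1,1)$. Those of the second kind lie in the horizontal $2$-category of a hom of $C$, which has adjoints. Reversing directions in $C$ exchanges the first and third kinds, and exchanges left and right adjoints. So it suffices to find a right adjoint of $l=(1,v,1)\colon a\to va$.

Choose an adjunction $v\dashv w$ whose unit is a $j$-arrow $\theta\colon1\to wv$. Let $\beta\colon wva\to a$ be the conjoint of $\theta a$, and put $r=(1,w,\beta)$. The cocartesian square $1_a\to\beta$ gives a $2$-morphism $1\to rl$. We claim that it induces an equivalence
$$\mathrm{Map}(gr,g')\to\mathrm{Map}(g,g'l)$$
for all $g=(u'',v'',\gamma)$ out of $a$ and $g'=(u',v',\gamma')$ out of $va$ with a common target.

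On the component $\varphi$, this map is the identity. On the component $\psi$, it is the equivalence $\mathrm{Map}(v''w,v')\simeq\mathrm{Map}(v'',v'v)$. On the remaining square, it is precomposition with the whiskered square $\gamma\to\gamma\circ v''\beta$, which is cocartesian by Lemma 1.4. This proves the claim, and $l\dashv r$ by the Yoneda lemma. ∎

*Proof of Proposition 2.3.* For $1\le k\le n$, let $\mathcal G_k$ be the category of $n$-uple categories $X$ such that:

* (a) $X_{0,m_2,\dots,m_n}$ is independent of $m_2,\dots,m_k$;
* (b) $(F_{A,e})$ holds if $1\in A$ or $A\subseteq\{k+1,\dots,n\}$;
* (c) if $k\ge2$, the $(\infty,2)$-category $X^{1,k}(K)$ has adjoints for all $K$ in the directions greater than $k$.

Thus $\mathcal G_1=\mathrm{Fib}_n$. We show that $\mathcal G_{k-1}\simeq\mathcal G_k$ for $k\ge2$.

*From $\mathcal G_{k-1}$ to $\mathcal G_k$.* Let $X\in\mathcal G_{k-1}$. By Remark 1.7, every $X^{1,k}(K)$ is an equipment, so it has the form $\mathrm{Sq}(H(K),V(K))$. The $H(K)$ form a subobject $X'\subseteq X$.

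Write a representable $K$ as $K'\boxtimes K''$, with $K'$ in the directions $2,\dots,k-1$ and $K''$ in those greater than $k$. By Remark 1.7, the transpose of $X^{1,k}(K'')$ is also an equipment. So $H(K'')$ has adjoints, and $V(K'')$ contains all its arrows. By (a), we have $V(K)=V(K'')$. Therefore
$$V(K)\text{ is the underlying category of }H(K''),\text{ embedded in }H(K)\text{ by degeneracy.}\tag{$*$}$$
Every map between objects of the form $X'$ preserves these subcategories. Hence $X\mapsto X'$ is fully faithful by Theorem 1.5.

We have just checked (a) and (c) for $X'$. If $1\in A$, the functor in $(F_{A,e})$ for $X'$ is a pullback of the one for $X$, since membership in $X'$ is tested on the boundary. If $A\subseteq\{k+1,\dots,n\}$, it is unchanged or is a functor between groupoids. So $X'\in\mathcal G_k$.

*From $\mathcal G_k$ to $\mathcal G_{k-1}$.* Given $X'\in\mathcal G_k$, put $H(K)=(X')^{1,k}(K)$ and define $V(K)$ by $(*)$. Define $X$ by
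$$X^{1,k}(K)=\mathrm{Sq}(H(K),V(K)).$$
Since $\mathrm{Sq}$ preserves limits, $X$ is an $n$-uple category, and it satisfies (a). By (c) for $X'$, every $X^{1,k}(K)$ is an equipment, and so is the transpose of $X^{1,k}(K'')$.

To check (b), let $1\in A$ or $A\subseteq\{k,\dots,n\}$. There are four cases.

1. If $k\notin A\cup\{e\}$, the functor in $(F_{A,e})$ is the one for $X'$.
2. Suppose that $k\in A\cup\{e\}$ and $1\notin A\cup\{e\}$. If $e<k$, we have a functor between groupoids. Otherwise $(*)$ identifies it with the functor for $X'$ in which direction $k$ is replaced by direction $1$.
3. If $1,k\in A$, the functor is a pullback of the one for $X'$, by the description of squares after Theorem 1.5.
4. Suppose that $\{1,k\}=\{s,e\}$ and $A=\{s\}\sqcup A'$. Then $X^{s,e}(\square^{A'})\to X^{s,e}(\partial\square^{A'})$ is a map of equipments. Up to opposites, it acts on fibres as $H(\square^{A'})\to H(\partial\square^{A'})$ acts on hom-categories. These functors are bicartesian by $(F_{A'\cup\{1\},k})$ for $X'$. So Lemma 2.8 applies.

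To check (c), let $j=k-1\ge2$. Having adjoints is stable under limits, by Theorem 1.5 and Lemma 1.4(3). It therefore suffices to treat $X^{1,j}(K'')$ and $X^{1,j}(\Delta[1]_k\boxtimes K'')$.

Consider the triple category obtained from $X'$ in the directions $1,j,k$ at $K''$. It is a category enriched in double categories. Its homs and their transposes are equipments by (b), and its arrows have adjoints by (c). The two assertions are now those of Lemma 2.9. This proves $\mathcal G_{k-1}\simeq\mathcal G_k$.

*The induction on $n$.* The case $n=1$ is clear. If $X_0$ is constant, condition (b) for $k=n$ says that $X_1$ lies in $\mathrm{Fib}_{n-1}$. Indeed, the functors in the two conditions differ by a pullback of a map of spaces.

So $\mathcal G_n$ consists of the complete Segal objects in $\mathrm{Fib}_{n-1}$ with constant $X_0$ whose arrows have adjoints. By Lemma 2.9, adjoints may be tested in direction $2$. The equivalence $G\colon\mathrm{Fib}_{n-1}\simeq\mathrm{AdjCat}_{n-1}$ preserves constant objects and pullbacks over them. By Remark 1.2, it therefore identifies $\mathcal G_n$ with $\mathrm{AdjCat}_n$. The composite of all these equivalences is $G$. ∎

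### 2.3. Proof of Proposition 2.4

A map $\mathcal DX\to\mathcal DY$ *preserves meshes* if it carries $\mathcal D^\Sigma X$ into $\mathcal D^\Sigma Y$ for every mesh over every $S$. The proposition follows from the next two lemmas.

**Lemma 2.10.** *The functor $\mathcal D$ identifies $\mathrm{Map}(X,Y)$ with the space of maps $\mathcal DX\to\mathcal DY$ that preserve meshes.*

*Proof.* Consider the category of triples $(S,O,\Sigma)$, where a morphism $f$ to $(S,O,\Sigma)$ from $(S',O',\Sigma')$ must satisfy $f^{-1}\Sigma\subseteq\Sigma'$. On this category we have the presheaf $NX(S,O,\Sigma)=\mathcal D^\Sigma X(O)$. Since $\mathcal DX$ is the union of the subsheaves $\mathcal D^\Sigma X$, the maps that preserve meshes form the space $\mathrm{Map}(NX,NY)$.

Let $ZX$ be the colimit of the grid complexes $Q(S,O,\Sigma)$ over the category of elements of $NX$. Since $NY$ is a subobject of $\mathrm{Map}(Q,Y)$, we have a monomorphism
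$$\mathrm{Map}(NX,NY)\hookrightarrow\mathrm{Map}(ZX,Y).\tag{$**$}$$

Let $X^{\mathbb R}$ be the $n$-simplicial space of pairs $(x,t)$, where $t$ is a grid and $x$ is an element of $X$ that is degenerate wherever $t$ is. The set of grids is discrete here. This is an iterated form of Segal's unravelling [Seg]. We claim that reading off labels gives an equivalence $ZX\to X^{\mathbb R}$.

Fix a grid $t$. Deleting repetitions, we may assume that its chains are strictly increasing. Let $Z_t(S)$ be the space of germs, along $S\times\mathrm{box}(t)$, of diagrams subordinate to a mesh for which $t$ is everywhere regular. This is a presheaf on polyhedra over $T$.

The summand of $ZX$ indexed by $t$ is the realization of $Z_t$, where realization is the colimit-preserving extension of $S\mapsto|S|$. To see this, replace $NX$ by a representable presheaf: both sides then give $|S_t|$. Realization sends homotopies parametrized by $[0,1]$ to homotopies.

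Let $t_0<\dots<t_m$ be the last chain of $t$, and let $t'$ consist of the other chains. Evaluating on the last chain gives a map
$$\mathrm{ev}\colon Z_t(X)\to Z_{t'}(X_{\bullet,\dots,\bullet,m}).$$
It has a section, which places the $i$-th arrow on a horizontal wall at a fixed height $c_i\in(t_{i-1},t_i)$.

For $\lambda\ge0$, move the part of $\Sigma^n$ between the heights $t_{i-1}$ and $t_i$ by
$$y\longmapsto\max\bigl(c_i-\lambda,\ \min(y,\,c_i+\lambda)\bigr).$$
The images form a wall with the additional parameter $\lambda$. Its gaps map to the old gaps as follows. Within the same interval, a height $y$ is sent to

* the gap of $y$, if $|y-c_i|<\lambda$;
* the gap of $t_i$, if $y\ge c_i+\lambda$;
* the gap of $t_{i-1}$, if $y\le c_i-\lambda$.

These prescriptions agree near every point outside the new wall. They define a natural map of sheaves of linear orders, along which we pull back the labels. For large $\lambda$ nothing changes. For $\lambda=0$ we obtain $\mathrm{ev}$ followed by its section. So $\mathrm{ev}$ is an equivalence after realization.

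After $n$ such steps we reach the presheaf $S\mapsto\mathrm{Map}(|S|,X_{m_1,\dots,m_n})$. Its realization is $X_{m_1,\dots,m_n}\times|T|$. As $T$ is contractible, the claim follows.

For a category $C$, the functor $C^{\mathbb R}\to C$ is a localization by Lemma 1.8(1), since the lifts of a chain form a directed poset. Apply this in each direction. We find that $\mathrm{Map}(X,Y)$ is the subspace of $\mathrm{Map}(ZX,Y)$ consisting of the maps that invert each $k$-edge $(x,t)$ with $x$ degenerate in direction $k$.

Such an edge is the label of a diagram with $\Sigma^k=\varnothing$, so it is inverted by every map that preserves meshes. The image of the monomorphism $(**)$ is therefore exactly $\mathrm{Map}(X,Y)$. ∎

The next lemma is the step that resembles [ORV]: the missing markings are forced by two-out-of-six.

**Lemma 2.11.** *Every equivalence $\alpha\colon\mathcal DX\to\mathcal DY$ in $\mathcal B(T\times\mathbb R^n)$ preserves meshes.*

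*Proof.* By Lemma 1.12, it suffices to prove the following for all equivalences $\alpha$ and all $k$.

> If $D$ is subordinate near $p$ to a mesh with $\Sigma^k=\varnothing$, then $c_p(\alpha D)$ is $k$-invertible.

We use induction on $k$. By the induction hypothesis and Lemma 1.12, applying $\alpha$ or $\alpha^{-1}$ never requires enlarging the first $k-1$ walls.

Restricting to a fibre, we assume that $S$ is a point and $p=0$. Write the coordinates as $(b,y,z)$ with $y=x_k$, and put $D'=\alpha D$. We work near the origin. All diagrams below have the same first $k-1$ walls as $D$.

We shall use PL families $g_\lambda\colon\mathbb R\to\mathbb R$, for $\lambda\in[0,1]$, that are the identity outside a compact set. We always apply them at a small scale $\epsilon$, by substituting $\epsilon g_\lambda(y/\epsilon)$ for $y$. This is a PL family over the cone $C=\{(\epsilon,\epsilon\lambda)\}$, and it is the identity at the apex.

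*Step 1: moving the wall of $D'$ away.* Choose a PL homeomorphism $h$ supported in $[-2,5]$ with $h(4)=-1$. Put
$$E'=h^*D',\qquad E=\alpha^{-1}E'.$$
These are families in $\epsilon\geq0$. For small $\epsilon>0$, the $k$-th wall of $E'$ misses $\{b=0\}\times[-4\epsilon,3\epsilon]$. On $\{y<-2\epsilon\}$ we have $E'\simeq D'$, and hence $E\simeq D$.

*Step 2: deforming $E$ so that it begins with $D$.* Choose a PL isotopy $g_\lambda$ for $0\le\lambda\le1/2$, supported in $[-3,2]$, with $g_0=\mathrm{id}$ and $g_{1/2}(1)<-2$. Put $E_\lambda=g_\lambda^*E$. Then $E_{1/2}\simeq g_{1/2}^*D$ on $\{y<\epsilon\}$.

Continue $g_\lambda$ for $1/2\le\lambda\le1$ through PL maps, not necessarily monotone. Keep it fixed outside $[-3,3/4]$, and end at a map that is the identity on $(-\infty,1/2]$. By Remark 1.13(2), the diagram $g_\lambda^*D$ is defined. For $\epsilon>0$, define $E_\lambda$ by gluing $g_\lambda^*D$ on $\{y<\epsilon\}$ to $E_{1/2}$ on $\{y>3\epsilon/4\}$.

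We obtain a family over $C\setminus\{0\}$ such that
$$E_0=E,\qquad E_\lambda\simeq E\ \text{ for }y\notin[-3\epsilon,2\epsilon],\qquad E_1\simeq D\ \text{ for }y<\epsilon/2.$$

*Step 3: choosing a box.* The family $E_\lambda$ is subordinate to a union of pullbacks of meshes for $D$ and $E$. This mesh is defined over all of $C$. Since $\alpha$ preserves bounded subsheaves, $\alpha E_\lambda$ is also subordinate, near the origin, to a mesh $\Sigma'$ defined over a neighbourhood of the apex.

Choose a box $R_z$ in the last $n-k$ coordinates, small enough for computing $c_0(D')$. Choose it so that its faces are regular for $\Sigma'$ at the apex and at $(b,y)=0$. Regularity is open, so they remain regular for all $\lambda$ and all small $\epsilon,b,y$.

Now fix a small $\epsilon>0$, and then a sufficiently small regular box $R_b$ in the first $k-1$ coordinates. Near the heights $-4\epsilon$ and $3\epsilon$, the diagram $\alpha E_\lambda$ agrees with $E'$, which has no $k$-th wall there. By Lemma 1.12, we may remove neighbourhoods of these two faces from the $k$-th wall. The box
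$$R=R_b\times[-4\epsilon,3\epsilon]\times R_z$$
is then regular for the whole family $\alpha E_\lambda$, with $0\le\lambda\le1$.

*Step 4: two-out-of-six.* The labels of $R$ form a path of cubes of $Y$. At $\lambda=0$ the label is $k$-invertible by Step 1. Hence it is also $k$-invertible at $\lambda=1$.

Cutting $R$ at $y=\epsilon/4$ writes the latter label as $v\circ c_0(D')$ in direction $k$, because $\alpha E_1\simeq D'$ below $\epsilon/2$. The same argument with $y$ reversed gives a cube $v'$ for which $c_0(D')\circ v'$ is invertible. By two-out-of-six, $c_0(D')$ is $k$-invertible. ∎

### 2.4. Proof of Proposition 2.5

We describe planar diagrams in a way that treats the two coordinates equally.

Let $\Lambda$ be a finite set of lines in $\mathbb R^2$. Its *vertices* are the intersections of non-parallel lines. A grid $(x_0\le\dots\le x_m;\,y_0\le\dots\le y_l)$ is *transverse* if no node $(x_i,y_j)$ lies on a line of $\Lambda$ and no segment of the grid contains a vertex.

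For an open set $O$, the transverse grids whose rectangle lies in $O$ form a bisimplicial set $M(O,\Lambda)$. An $x$-edge $(x_0\le x_1;y_\bullet)$ is *thin* if $(x;y_\bullet)$ is transverse for every $x\in[x_0,x_1]$. Thin $y$-edges are defined symmetrically.

For a double category $Y$, with $x$ horizontal, let $\Xi^\Lambda Y(O)$ be the space of maps $M(O,\Lambda)\to Y$ that invert the thin edges in both directions.

The arrangement $\Lambda$ also determines a mesh. The wall $\Sigma^x$ consists of the abscissae of the vertices and of the vertical lines. The wall $\Sigma^y$ is the union of the non-vertical lines. Regular grids for this mesh are transverse, and their thin edges are thin.

**Lemma 2.12.** *Suppose that $\Lambda$ contains the vertical line through each of its vertices. If $Y$ is an equipment, then restriction to regular grids is an equivalence*
$$\Xi^\Lambda Y(O)\to\Xi^{\Sigma^y}\Xi^{\Sigma^x}Y(O).$$

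*Proof.* Write $M=M(O,\Lambda)$. The regular grids form the subobject $M^0$ of grids whose horizontal segments meet no slanted line.

*Step 1: inverting the thin $x$-edges.* Fix $y_\bullet$, with no $y_j$ the height of a horizontal line of $\Lambda$. Let $U$ be the open set of those $x$ with $\{x\}\times[y_0,y_l]\subset O$. Let $A\subset U$ be the finite set of abscissae at which some line $y=y_j$ meets $\Lambda$.

After inverting thin edges, the category of grids with heights $y_\bullet$ becomes a free category. Its objects are the components of $U\setminus A$. It has one generating arrow for each $a\in A$ such that no $(a,y_j)$ is a vertex. For $M^0$ we get the same objects, but only the generators on vertical lines. Call these levelwise localizations $\overline M$ and $\overline M{}^0$.

For $a\notin\Sigma^x$, let $P_a$ be the poset of heights $y$ with $(a,y)\in O$ that are not heights of horizontal lines. Two heights are comparable when the segment between them lies in $O$. Let $P_a^0\subseteq P_a$ consist of the heights for which $(a,y)$ is on no line. Crossing the abscissa $a$ defines a square
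$$\begin{array}{ccc}
\coprod_a\bigl(\Delta[1]\boxtimes P_a^0\ \cup\ \partial\Delta[1]\boxtimes P_a\bigr)&\longrightarrow&\overline M{}^0\\
\downarrow&&\downarrow\\
\coprod_a\Delta[1]\boxtimes P_a&\longrightarrow&\overline M.
\end{array}$$
For each $y_\bullet$ this square attaches exactly the missing generators. So it is levelwise a pushout of categories.

*Step 2: describing the extensions.* Fix a map $D\colon\overline M{}^0\to Y$ that inverts thin $y$-edges. By Step 1, extending $D$ to $\overline M$ amounts to extending, for each $a$, a functor $P_a^0\to Y_1$ to $P_a$, over a given functor $P_a\to Y_0^2$.

The given functors invert all arrows that cross no line. An extension therefore consists of one factorization for each point $q\in O$ that lies on a slanted line and is not a vertex:
$$1_f=\varepsilon_q\circ\eta_q,\qquad\text{through a horizontal arrow }h_q.$$
Here $f$ is the vertical arrow labelling the line at $q$. Depending on the sign of the slope, the factorization has the boundary of a companion datum or of a conjoint datum.

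*Step 3: imposing the thin $y$-edges.* The rectangle of a thin $y$-edge contains no vertex, and lines cross it only from bottom to top. By cutting it in both directions, we reduce to rectangles that meet at most one line. Those that meet no slanted line lie in $M^0$.

Suppose that a slanted line enters the rectangle at $q$ and leaves it at $q'$. The label is then the horizontal composite $c_{qq'}\colon h_q\to h_{q'}$ of $\varepsilon_q$ and $\eta_{q'}$. The interchange law gives
$$c_{qq'}\circ c_{qq}\simeq c_{qq'},\qquad c_{qq'}\circ\eta_q\simeq\eta_{q'},$$
where $c_{qq}$ is the horizontal composite of $\varepsilon_q$ and $\eta_q$.

If all these labels are invertible, the first relation shows that each $c_{qq}$ is invertible. So each factorization is a companion or conjoint datum. Conversely, for such data all $\eta_q$ are cocartesian, and the second relation shows that $c_{qq'}$ is invertible.

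The fibre of the restriction map over $D$ is thus a product of spaces of companion and conjoint data. It is contractible by Lemma 1.4. ∎

**Remark 2.13.** The proof shows that the horizontal and vertical arrows crossing a slanted line are companions for one sign of the slope, and conjoints for the other. For a line parallel to an axis, every transverse grid is already regular.

*Proof of Proposition 2.5.* Let $\sigma$ exchange $x=x_k$ and $y=x_{k+1}$, and put $B=S\times\mathbb R^{k-1}$. Fix the first $k-1$ walls and the simplicial degrees in the directions greater than $k+1$. Then
$$Y=\Xi^{\Sigma^{k-1}}\cdots\Xi^{\Sigma^1}X$$
is a sheaf of double categories on $B$. Its values are limits of double categories of the form $X^{k,k+1}(K)$. By Remark 1.7 and Lemma 1.4(3), these values and their transposes are equipments.

An *arrangement over $B$* is a finite set $\Lambda$ of families of lines $ux+vy=c(b)$, with $(u,v)\ne0$ constant and $c$ a PL function on $B$. Its vertices vary continuously, so transversality and thinness are open conditions on $b$. For $O\subseteq B\times\mathbb R^2$, we thus obtain a marked bisimplicial sheaf $M(O,\Lambda)$ on $B$ whose stalks are those considered above. We define $\Xi^\Lambda Y(O)$ as before.

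Suppose that $\Lambda$ contains the vertical lines through its vertices. Collapse the thin edges and apply Lemma 1.8(2), with $\mathcal C$ the category of equipments. Lemma 2.12 then gives
$$\Xi^\Lambda Y\simeq\Xi^{\Sigma^y}\Xi^{\Sigma^x}Y.$$

Arrangements of this kind are cofinal among all arrangements. Moreover, every pair of walls $(\Sigma^k,\Sigma^{k+1})$ is locally contained in the pair determined by one of them. Indeed, each simplex of a wall projects injectively to the base, so a wall is locally contained in finitely many graphs of affine functions.

Restriction to regular grids therefore identifies $\mathcal DX$ with the sheafification of
$$\operatorname*{colim}\ \Xi^{\Sigma^n}\cdots\Xi^{\Sigma^{k+2}}\ \Xi^{\Lambda}\ \Xi^{\Sigma^{k-1}}\cdots\Xi^{\Sigma^1}X,$$
where the colimit runs over all arrangements and all the displayed walls. This identification is natural in $S$ and $X$. It identifies the bounded subsheaves with those locally contained in the image of a single term.

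The last description is symmetric in $x$ and $y$. Applying the same argument with $x$ and $y$ exchanged gives $\sigma^*\mathcal DX\simeq\mathcal D(\sigma X)$. ∎
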